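\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[A spectral obstruction to matricial stability]{A spectral obstruction to matricial stability of discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an MF-group is not matricially stable if it has an infinite finitely generated subgroup whose first $\ell^2$-Laplacian is invertible. The obstruction passes to larger groups and requires no $\gamma$-element. It is also invisible to K-theory: the approximate representations that witness it can be deformed to genuine ones. It applies to every MF-group that contains $\F_2\times\F_2$, an infinite Kazhdan group, or a lattice of a symmetric space of noncompact type other than $\mathbb H^2$ and $\mathbb H^3$. The proof compares the number of approximate representations near a finite regular representation with the number of genuine ones.
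\end{abstract}
\maketitle

\section{Introduction}

An almost multiplicative map into a unitary group need not be close to a representation. The examples of Kazhdan \cite{Kaz} and Voiculescu \cite{Voi} are detected by a winding number, and since the work of Connes, Gromov and Moscovici \cite{CGM} such invariants have been understood through the K-theory of almost flat bundles.

Groups will be countable and representations unitary, and $\|\cdot\|$ is the operator norm. A unital map $\varphi:G\to U(n)$ is \emph{$(E,\varepsilon)$-multiplicative} if $\|\varphi(gh)-\varphi(g)\varphi(h)\|\le\varepsilon$ for $g,h\in E$. An \emph{asymptotic homomorphism} is a sequence $\varphi_j:G\to U(n_j)$ which is eventually $(E,\varepsilon)$-multiplicative for each finite $E$ and each $\varepsilon>0$. The group is \emph{MF} if some asymptotic homomorphism satisfies $\limsup_j\|\varphi_j(g)-1\|>0$ for all $g\ne e$; residually finite groups are examples. It is \emph{matricially stable} \cite{ESS} if every asymptotic homomorphism admits representations $\pi_j:G\to U(n_j)$ with $\|\varphi_j(g)-\pi_j(g)\|\to0$ for all $g$.

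Dadarlat \cite{Dad} proved that an MF-group with a $\gamma$-element is not matricially stable if $H^{2k}(G,\Q)\neq0$ for some $k\ge1$. This leaves open what happens when the even cohomology vanishes, and whether an asymptotic homomorphism with trivial K-theoretic invariants can be perturbed to representations. Our aim is to give an obstruction of a different kind, which bears on both questions.

A representation is \emph{tempered} if it is weakly contained in the regular representation. We say that a finitely generated group $H$ has a \emph{spectral gap in degree one} if $H^1(H,V)=0$ for all tempered $V$. For finitely presented $H$, this means that zero is not in the spectrum of the Laplacian on the $\ell^2$-cochains of degree one of the Cayley $2$-complex (Proposition~\ref{prop:gap}). The condition is familiar from the zero-in-the-spectrum problem \cite{Lott}, and it is much weaker than property (T).

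\begin{theorem}\label{thm:1}
Let $G$ be a countable MF-group. If $G$ contains an infinite finitely generated subgroup with a spectral gap in degree one, then $G$ is not matricially stable.
\end{theorem}

Bader, Lubotzky, Sauer and Weinberger \cite{BLSW} deduced from Dadarlat's theorem that cocompact lattices in semisimple Lie groups are not matricially stable, with possible exceptions in $SL_3(\R)$ and in $SO(n,1)$ for $n$ odd. Theorem~\ref{thm:1} removes all these exceptions other than $SO(3,1)$. It also covers non-uniform lattices, and groups that merely contain a lattice.

\begin{corollary}\label{cor:lattice}
Let $\Gamma$ be a lattice in a nontrivial connected linear semisimple Lie group without compact factors, whose symmetric space is neither $\mathbb H^2$ nor $\mathbb H^3$. Then no MF-group containing $\Gamma$ is matricially stable.
\end{corollary}

In particular, the fundamental group of a finite volume hyperbolic manifold of dimension at least four is never matricially stable, whatever its cohomology. Mapping class groups, automorphism groups of free groups and Coxeter groups are discussed in Section~\ref{sec:ex}.

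Theorem~\ref{thm:1} follows from a more precise statement, which is of interest even for groups already known to be unstable.

\begin{theorem}\label{thm:2}
Let $G$ be a countable group whose finitely generated subgroups are residually finite. Let $H\subset G$ be an infinite finitely generated subgroup with a spectral gap in degree one. There are $\delta>0$ and a finite set $E_0\subset H$ with the following property. For every finite $E\subset G$ and $\varepsilon>0$ there is a continuous path $\varphi_t:G\to U(n)$, $0\le t\le1$, of $(E,\varepsilon)$-multiplicative maps such that
\begin{itemize}
\item[(i)] $\varphi_0$ is a representation on the subgroup generated by $E$;
\item[(ii)] $\max_{g\in E_0}\|\varphi_1(g)-\alpha(g)\|>\delta$ for every representation $\alpha:H\to U(n)$.
\end{itemize}
\end{theorem}

Thus, for these groups, no homotopy invariant of approximate representations can decide whether they are perturbable. This complements the results of Willett \cite{Wil}, where the vanishing of K-theoretic invariants gives a perturbation after a direct summand is added.

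The proof is a counting argument. Take a sum $\rho$ of regular representations of a large finite quotient, of dimension $n$. On the one hand, the representations of $H$ in a small operator norm ball around $\rho$ fall into only $e^{o(n^2)}$ classes, up to unitary equivalence and an arbitrarily small Hilbert--Schmidt error. On the other hand, the same ball contains approximate representations that record an arbitrary tuple of small matrices, of size proportional to $n$. To perturb all of these would take at least $e^{an^2}$ classes, with $a>0$.

The first step is the main new point. Iterated covering estimates for unitary orbits are due to Jung \cite{Jung}, and were developed by Shlyakhtenko \cite{Shl} and by Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJK}. They give bounds of the form $e^{Cn^2}$, which would not suffice here. For the second step we use the representations of free groups of Pytlik and Szwarc \cite{PS}, in the operator-valued form of Bo\.zejko \cite{Boz}. Their uniform continuity was applied to Ulam stability by Burger, Ozawa and Thom \cite{BOT}, and a matrix version appears in \cite{Ulam}. We transfer them to nonamenable groups through the theorem of Gaboriau and Lyons \cite{GL}, in the spirit of Epstein and Monod \cite{EM}. The count of random tuples follows ideas of Haagerup and Thorbj{\o}rnsen \cite{HT} and Pisier \cite{Pis}. A different source of instability, the absence of completely positive liftings, was found by Ioana, Spaas and Wiersma \cite{ISW} for certain groups with relative property (T).

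Our argument makes no claim about the weak or flexible forms of stability of \cite{Dad} and \cite{LS}. It also needs the gap, and not only the vanishing of the first $\ell^2$-Betti number; this is why $\mathbb H^3$ is excluded above.

Section~\ref{sec:gap} collects the facts about Laplacians that we need. The upper bound is proved in Section~\ref{sec:count}. The approximate representations are constructed in Section~\ref{sec:free}, which ends with the proofs of Theorems~\ref{thm:1} and~\ref{thm:2}. Section~\ref{sec:af} gives a consequence for almost flat bundles.

\section{Examples}\label{sec:ex}

We begin with two sources of groups with a spectral gap in degree one. Kazhdan groups have the gap, since their first cohomology vanishes with all unitary coefficients \cite{BHV}.

So does a product $H_1\times H_2$ of finitely generated nonamenable groups. Indeed, let $b$ be a cocycle with values in a tempered representation $V$. For $s\in H_1$ and $h\in H_2$ we have $(s-1)b(h)=(h-1)b(s)$. Since $H_1$ has no almost invariant vectors in $V$, it follows that $b$ is bounded on $H_2$. By symmetry $b$ is bounded, and hence is a coboundary.

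\begin{corollary}\label{cor:sub}
A matricially stable MF-group contains neither an infinite Kazhdan group nor a product of two nonamenable groups.
\end{corollary}

Here we used that a nonamenable group has a finitely generated nonamenable subgroup.

For a closed Riemannian manifold $M$, the analytic and combinatorial $L^2$-complexes of the universal cover have equivalent spectral behaviour near zero \cite[Ch.~2]{Luck}, \cite{Lott}. By Proposition~\ref{prop:gap}, $\pi_1(M)$ therefore has a spectral gap in degree one if the Hodge Laplacian on $L^2$ one-forms of $\widetilde M$ is invertible.

\begin{corollary}\label{cor:mfd}
Let $M$ be a closed Riemannian manifold whose fundamental group is infinite and matricially stable. If $\pi_1(M)$ is MF, then zero is in the spectrum of the Laplacian on the square integrable one-forms of $\widetilde M$.
\end{corollary}

\noindent\textbf{Proof of Corollary~\ref{cor:lattice}.}
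Let $L$ be the Lie group, $K$ a maximal compact subgroup, $d=\dim L/K$ and $m=\operatorname{rk}_\C L-\operatorname{rk}_\C K$. We may assume that $\Gamma$ is torsion free. If $\Gamma$ is reducible, Corollary~\ref{cor:sub} applies.

By \cite[Thm.~1.1]{Olb}, zero is in the spectrum of the Laplacian on $L^2$ $p$-forms of $L/K$ only if $(d-m)/2\le p\le(d+m)/2$. One has $d-m\ge4$ except for $\mathbb H^2$ and $\mathbb H^3$. Hence every torsion free cocompact lattice in $L$ has a spectral gap in degree one.

Suppose that $\Gamma$ is irreducible and non-uniform. Shalom proved that $\Gamma$ is then square integrable, so that its affine isometric actions on Hilbert spaces can be induced to $L$; see \cite[\S3]{Sh1} for rank one and \cite[\S2]{Sh2} for higher rank. Consider such an action with tempered linear part $V$. The induced representation of $L$ is tempered, and so is its restriction to a torsion free cocompact lattice, which exists by Borel's theorem. That lattice has a fixed point in the induced action. Hence $L$ has a bounded orbit, and so a fixed point. This is an almost everywhere constant $\Gamma$-equivariant map $L\to V$, whose value is fixed by $\Gamma$. Thus $H^1(\Gamma,V)=0$, and Theorem~\ref{thm:1} applies.\qed

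\medskip
The cohomological criterion was applied in \cite{Dad} to mapping class groups of genus $g\ge3$, and to $\mathrm{Aut}(\F_n)$ and $\mathrm{Out}(\F_n)$ for $n=4,6,8$.

\begin{corollary}
The groups $\mathrm{Mod}(S_g)$ for $g\ge2$, and $\mathrm{Aut}(\F_n)$ and $\mathrm{Out}(\F_n)$ for $n\ge3$, are not matricially stable.
\end{corollary}
\begin{proof}
These groups are residually finite \cite{Bau}, \cite{Gro}, and they contain $\F_2\times\F_2$. For $\mathrm{Mod}(S_g)$, use free groups supported on two disjoint one-holed tori. For the other groups, use the automorphisms $x_3\mapsto ux_3v^{-1}$, $u,v\in\langle x_1,x_2\rangle$, which fix the remaining generators.
\end{proof}

\begin{example}
A Coxeter group has the rational cohomology of a point, because it acts properly on a contractible complex with contractible quotient \cite{Davis}. So the criterion of \cite{Dad} never applies to it. By Corollary~\ref{cor:lattice}, a Coxeter group is not matricially stable if it contains a lattice of $\mathbb H^n$ with $n\ge4$. An example is the reflection group of the right-angled $120$-cell, which is word hyperbolic.
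\end{example}

\section{Groups with a spectral gap}\label{sec:gap}

Let $H$ be generated by a finite set $S$, with word length $|\cdot|$. Let $R$ be a finite set of words in $S$ that are trivial in $H$. For a unitary $H$-module $V$, define $d_0:V\to V^S$ and $d_1:V^S\to V^R$ by
\[
(d_0x)_s=s\cdot x-x,\qquad (d_1y)_r=\sum_{s\in S}\frac{\partial r}{\partial s}\cdot y_s,
\]
using Fox derivatives. Put $\Delta_0=d_0^*d_0$ and $\Delta_1=d_0d_0^*+d_1^*d_1$. All these operators are given by matrices over $\Z[H]$. Since $d_1d_0=0$,
\begin{equation}\label{eq:comm}
\Delta_1d_0=d_0\Delta_0.
\end{equation}
A tuple $y\in V^S$ extends to a cocycle on $H$ if and only if $d_1y=0$ for every choice of $R$.

\begin{proposition}\label{prop:gap}
The group $H$ has a spectral gap in degree one if and only if there are $R$ and $0<c\le1$ such that $\Delta_1\ge2c$ on $\ell^2(H)^S$. If $H$ is finitely presented, any finite set of defining relators can serve as $R$. If the inequality holds and $H$ is infinite, then also $\Delta_0\ge2c$ on $\ell^2(H)$, and $H$ is nonamenable.
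\end{proposition}
\begin{proof}
If the inequality holds, $\Delta_1$ is invertible for every tempered $V$. Write a cocycle as $y=\Delta_1z$. Then $d_1d_1^*d_1z=d_1y=0$, so $d_1^*d_1z=0$ and $y=d_0d_0^*z$.

Conversely, let $R_j$ be an increasing sequence of finite sets whose union is a set of defining relators. Suppose that the inequality fails for each $R_j$ and all $c$. We find unit vectors $y_j$ with $\|d_0^*y_j\|\to0$ and $\|d_1y_j\|\to0$, where $d_1$ refers to $R_j$. In an ultrapower of $\ell^2(H)$, which is tempered, they define a nonzero cocycle orthogonal to all coboundaries.

Finally, $\langle\Delta_1d_0x,d_0x\rangle=\|\Delta_0x\|^2$ gives $\Delta_0^2\ge2c\Delta_0$. If $H$ is infinite, then $\Delta_0$ is injective on $\ell^2(H)$, so $\Delta_0\ge2c$.
\end{proof}

From now on $H$ is infinite, and $S,R,c$ are fixed as in the proposition. We give $M_n$ the norm $\|x\|_2=\tr(x^*x)^{1/2}$, where $\tr$ is the normalized trace, and $M_n^S$ the $\ell^2$-sum of these norms. Two representations $\alpha,\beta:H\to U(n)$ make $M_n$ into a unitary module by $h\cdot x=\alpha(h)x\beta(h)^*$. We call this the \emph{$(\alpha,\beta)$-action}.

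Let $\rho:H\to U(n)$ be a representation, and consider the $(\rho,\rho)$-action. Let $B(\rho)\subset M_n$ be spanned by the eigenvectors of $\Delta_0$ with eigenvalue $<c$, together with the components of the eigenvectors of $\Delta_1$ with eigenvalue $<c$. Put $b(\rho)=\dim B(\rho)$.

\begin{lemma}\label{lem:small}
If $\rho_j:H\to U(n_j)$ are representations with $\tr\rho_j(h)\to0$ for all $h\ne e$, then $b(\rho_j)=o(n_j^2)$.
\end{lemma}
\begin{proof}
The normalized character of the $(\rho_j,\rho_j)$-action is $|\tr\rho_j|^2$. So the normalized spectral measures of $\Delta_0$ and $\Delta_1$ converge in moments, and hence weakly, to those of the regular representation. The limits give no mass to the closed set $[0,c]$.
\end{proof}

\section{The first Laplacian and unitary orbits}\label{sec:count}

For a representation $\rho:H\to U(n)$ and $0<\eta\le1$, let $\V=\V(\rho,\eta)$ be the set of representations $\alpha:H\to U(n)$ with $\|\alpha(s)-\rho(s)\|\le\eta$ for all $s\in S$. We equip $\V$ with the pseudometric
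\[
\dist(\alpha,\beta)=\min_{u\in U(n)}\Big(\sum_{s\in S}\|u^*\alpha(s)u-\beta(s)\|_2^2\Big)^{1/2}.
\]
Equivalently, $\dist(\alpha,\beta)=\min_u\|d_0u\|_2$ for the $(\alpha,\beta)$-action.

\begin{theorem}\label{thm:cover}
There is $\eta\in(0,1]$ with the following property. For every $\sigma>0$ there is $K$ such that, for all $n$ and all representations $\rho:H\to U(n)$, the set $\V(\rho,\eta)$ is covered by at most $K^{b(\rho)+1}$ balls of radius $\sigma$ with centres in $\V(\rho,\eta)$.
\end{theorem}

It is essential that $\eta$ does not depend on $\sigma$. We will show that any ball is covered by few sets of diameter half its radius. The unitaries that realize $\dist$ are not controlled in operator norm, so we first compare quantities that do not change under conjugation.

Let $P$ be the orthogonal projection onto $B(\rho)$, applied componentwise on $M_n^S$. For $\alpha,\beta\in\V$, the operators of the $(\alpha,\beta)$-action are norm close to those of the $(\rho,\rho)$-action. Hence, for the $(\alpha,\beta)$-action and $N\ge1$,
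\begin{align}
\|(1-P)x\|_2&\le c^{-1/2}\|d_0x\|_2+C_0\eta\|x\|_2, &&x\in M_n,\label{eq:g0}\\
\|(1-P)y\|_2&\le c^{-N}\|\Delta_1^Ny\|_2+C_N\eta\|y\|_2, &&y\in M_n^S,\label{eq:g1}
\end{align}
where the constants depend only on $S,R,c$ and $N$.

Fix an integer $D\ge4|S|$ that bounds both the sum of the absolute values of all coefficients of $\Delta_1\in M_S(\Z[H])$ and the lengths of the group elements occurring in it. The spectra of $\Delta_0$ and $\Delta_1$ lie in $[0,D]$. Put
\[
L=\lceil72D^2/c^2\rceil,\qquad \omega=c/(18D).
\]

\begin{lemma}\label{lem:gram}
Given $\ell\ge1$ and $\epsilon>0$, there is $K$ such that the following holds for all sufficiently small $\eta$, uniformly in $\rho$. Let $\beta\in\V$, $t>0$ and $\mathcal U=\{\alpha\in\V:\dist(\alpha,\beta)\le t\}$. One can assign to each $\alpha\in\mathcal U$ a matrix $\xi_\alpha$ within $\|\cdot\|_2$-distance $\sqrt L\,t$ of a unitary, and partition $\mathcal U$ into at most $K^{b(\rho)}$ cells, so that for $\alpha,\alpha'$ in the same cell
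\[
\|\xi_\alpha^*\alpha(h)\xi_\alpha-\xi_{\alpha'}^*\alpha'(h)\xi_{\alpha'}\|_2\le\epsilon t,\qquad |h|\le\ell.
\]
\end{lemma}
\begin{proof}
Let $N$ be a large integer and $\nu>0$ a small number. We write $o(1)$ for a quantity that tends to $0$ as $\eta,\nu\to0$ with $N$ and $\ell$ fixed, uniformly in $\rho,\beta,t$. The constants in $O(\cdot)$ depend only on $S,R,c,\ell$.

\emph{Step 1: the matrices $\xi_\alpha$.} Define
\[
q(x)=\sum_{i=N}^{2N}\binom{2N}{i}x^i(1-x)^{2N-i},\qquad p(\lambda)=q\big((1-\lambda/D)^L\big).
\]
For $x\in[0,1]$ we have $0\le q(x)\le\min\{1,(4x)^N\}$. Markov's inequality for the binomial distribution gives $1-q(x)\le2(1-x)$. Since $x(1-x)^L\le1/L$, it follows that on $[0,D]$
\begin{equation}\label{eq:p}
0\le p\le1,\qquad (1-p(\lambda))^2\le L\lambda,\qquad \lambda^Np(\lambda)\le(4D/L)^N\le(c\omega)^N.
\end{equation}
The element $1-\Delta_0/D$ is a convex combination of group elements, so it contracts the operator norm on $M_n$. Therefore $p(\Delta_0)$ increases that norm by a factor of at most $\sum_i\binom{2N}{i}2^{2N-i}\le9^N$.

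For $\alpha\in\mathcal U$, write $h\cdot x$ for the $(\alpha,\beta)$-action and $h\circ x$ for the $(\beta,\beta)$-action. Choose a unitary $u$ with $\|d_0u\|_2\le t$, and put
\[
\xi=\xi_\alpha=p(\Delta_0)u,\qquad y=d_0\xi,\qquad w=(\xi^*y_s)_{s\in S}.
\]
By \eqref{eq:comm}, $y=p(\Delta_1)d_0u$. Thus \eqref{eq:p} gives
\begin{equation}\label{eq:xi}
\|\xi\|\le9^N,\quad \|\xi-u\|_2\le\sqrt L\,t,\quad \|y\|_2\le t,\quad \|\Delta_1^Ny\|_2\le(c\omega)^Nt.
\end{equation}

\emph{Step 2: the partition.} The triple $(Py,\,Pw,\,P(\xi^*\xi-1))$ lies in a space of complex dimension $(2|S|+1)b(\rho)$. Its norm is at most $t$ times a constant depending on $N$ and $L$. By the usual volume estimate, we can partition $\mathcal U$ into at most $K^{b(\rho)}$ cells, with $K=K(N,\nu)$, so that on each cell the triple varies by at most $\nu t$. Let $\alpha,\alpha'$ belong to one cell. We mark the objects attached to $\alpha'$ by a prime.

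\emph{Step 3: comparison of $y$ and $w$.} From \eqref{eq:g1} and \eqref{eq:xi},
\begin{equation}\label{eq:y}
\|y-y'\|_2\le(2\omega^N+o(1))t.
\end{equation}
For $h\in H$ put $y_h=h\cdot\xi-\xi$ and $z_{h,s}=y_h^*(h\cdot y_s)$. Then $\|y_h\|\le2\cdot9^N$, and $y_h$ is a sum of $|h|$ translates of the $\pm y_s$. The $(\alpha,\beta)$- and $(\alpha',\beta)$-actions of $h$ differ by at most $2\eta|h|$. So for $|h|\le\max\{DN,\ell\}$,
\begin{equation}\label{eq:z}
\|z_{h,s}-z'_{h,s}\|_2\le\big(4(|h|+1)(9\omega)^N+o(1)\big)t.
\end{equation}
The identity $h\circ(x^*x_1)=(h\cdot x)^*(h\cdot x_1)$ yields
\begin{equation}\label{eq:leib}
h\circ w_s=\xi^*(h\cdot y_s)+z_{h,s}.
\end{equation}
Consequently $\Delta_1^Nw$, taken for the $(\beta,\beta)$-action, differs from $\xi^*\Delta_1^Ny$ by linear combinations of the $z_{h,s}$ with $|h|\le DN$. The coefficients do not depend on $\alpha$, and their absolute values add up to at most $D^N$. As $9D\omega=c/2$, we get from \eqref{eq:xi} and \eqref{eq:z}
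\begin{align*}
\|\Delta_1^N(w-w')\|_2&\le\big(2(9c\omega)^N+4(DN+1)(9D\omega)^N+o(1)\big)t\\
&\le\big((4DN+6)(c/2)^N+o(1)\big)t.
\end{align*}
Now \eqref{eq:g1} and the choice of the partition give
\begin{equation}\label{eq:w}
\|w-w'\|_2\le\big(O(N2^{-N})+o(1)\big)t.
\end{equation}

\emph{Step 4: the matrix coefficients.} Put $k_h=\xi^*(h\cdot\xi)=\xi^*\alpha(h)\xi\beta(h)^*$. We have
\[
s\circ k_e-k_e=w_s+w_s^*+y_s^*y_s.
\]
By \eqref{eq:y} and \eqref{eq:w}, $d_0(k_e-k_e')$ satisfies a bound of the form \eqref{eq:w}. By \eqref{eq:g0} and the choice of the partition, so does $k_e-k_e'$. Next, \eqref{eq:leib} shows that
\[
k_{hs}-k_h=h\circ w_s-z_{h,s}.
\]
By induction on $|h|$, we obtain $\|k_h-k_h'\|_2\le(O(N2^{-N})+o(1))t$ for $|h|\le\ell$. It remains to take $N$ large, and then $\nu$ and $\eta$ small.
\end{proof}

If $\xi_\alpha$ had a bounded inverse, the lemma would give an approximate intertwiner between $\alpha$ and $\alpha'$ at once. In general we use the translates of $\xi_\alpha$ to cover all but a small, almost invariant subspace. On that subspace the identity matrix will serve as the intertwiner.

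\begin{lemma}\label{lem:half}
There are $\eta\in(0,1]$ and $K$ such that, for all $\rho$ and $t>0$, every ball of radius $t$ in $\V(\rho,\eta)$ is a union of at most $K^{b(\rho)+1}$ sets of diameter at most $t/2$.
\end{lemma}
\begin{proof}
Put $T=\sqrt L\,t$. Let $0<\kappa<1/2$, $J=\lceil\kappa^{-2}\rceil$ and $\theta_j=\kappa^{2j+2}$. In this proof the constants in $O(\cdot)$ depend only on $|S|$, $c$ and the constant $C_0$ of \eqref{eq:g0}. Apply Lemma~\ref{lem:gram} with
\[
\ell=2J,\qquad \epsilon=\kappa\theta_J/\#\{h:|h|\le J\},
\]
and take $\eta\le\kappa$.

\emph{Step 1: an almost invariant projection.} For $\alpha$ in the ball write $\xi=\xi_\alpha$, and let $u$ be a unitary with $\|\xi-u\|_2\le T$. Put
\[
A_j=\sum_{|h|\le j}\alpha(h)\xi\xi^*\alpha(h)^*,\qquad q_j=1_{[0,\theta_j)}(A_j).
\]
Since $\xi\xi^*\le A_j$, we have $\|q_j\xi\|\le1/2$. Hence $\|q_j\|_2=\|q_ju\|_2\le T+\|q_j\|_2/2$, that is, $\|q_j\|_2\le2T$. By telescoping, there is $0\le j<J$ with
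\[
\tr q_j-\tr q_{j+1}\le4\kappa^2T^2.
\]
Let $|g|\le1$. Then $\theta_j\alpha(g)(1-q_j)\alpha(g)^*\le A_{j+1}$, so that
\[
q_{j+1}\alpha(g)(1-q_j)\alpha(g)^*q_{j+1}\le\kappa^2q_{j+1}.
\]
It follows that
\begin{align*}
\|q_{j+1}-\alpha(g)q_j\alpha(g)^*\|_2^2&=\tr q_j-\tr q_{j+1}+2\tr\big(q_{j+1}\alpha(g)(1-q_j)\alpha(g)^*\big)\\
&\le12\kappa^2T^2.
\end{align*}
Thus $q_j-q_{j+1}$, $[\alpha(g),q_j]$ and $[\alpha(g),q_{j+1}]$ are all $O(\kappa T)$ in $\|\cdot\|_2$.

Refine the partition of Lemma~\ref{lem:gram} so that on each cell $j$ is constant and $Pq_j$ varies by at most $\kappa T$. The number of cells is at most $K^{b(\rho)+1}$, for a new constant $K$. Let $\alpha,\alpha'$ lie in one cell. Since $\|\alpha(s)-\alpha'(s)\|\le2\eta$ and $\|q_j'\|_2\le2T$, we also have $\|[\alpha(s),q_j']\|_2=O(\kappa T)$. Applying \eqref{eq:g0} to the $(\alpha,\alpha)$-action, we find
\begin{equation}\label{eq:qq}
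\|q_j-q_j'\|_2=O(\kappa T).
\end{equation}

\emph{Step 2: an intertwiner on the complement.} Put $f=1-q_j$. Let $\Xi$ be the row of matrices $(\alpha(h)\xi)_{|h|\le j}$, so that $\Xi\Xi^*=A_j$. Put $Z=\Xi^*A_j^{-1}f$, with the inverse taken on the range of $f$. Then $\Xi Z=f$ and $\|Z\|^2\le\theta_j^{-1}$.

Set $V=\Xi'Z$. For $|g|\le1$,
\[
V^*\alpha'(g)V-f\alpha(g)f=Z^*\big(\Xi'^*\alpha'(g)\Xi'-\Xi^*\alpha(g)\Xi\big)Z.
\]
Each block of the matrix in parentheses has $\|\cdot\|_2$-norm at most $\epsilon t$, by Lemma~\ref{lem:gram}. By the choice of $\epsilon$,
\begin{equation}\label{eq:V}
\|V^*\alpha'(g)V-f\alpha(g)f\|_2\le\kappa T.
\end{equation}
Moreover $\Xi'\Xi'^*\le A'_{j+1}$ gives $\|q'_{j+1}V\|\le(\theta_{j+1}/\theta_j)^{1/2}=\kappa$. Hence $\|q'_{j+1}V\|_2\le2\kappa T$.

We now make $V$ a contraction. Put $a=\max\{1,V^*V\}^{-1/2}$, in the sense of functional calculus, and $V_0=Va$. Since $V=Vf$, inequality \eqref{eq:V} with $g=e$ gives $\|1-a\|_2\le\kappa T$. Therefore $\|V_0\|\le1$ and, with errors measured in $\|\cdot\|_2$,
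\[
V_0^*\alpha'(g)V_0=f\alpha(g)f+O(\kappa T),\qquad q'_{j+1}V_0=O(\kappa T).
\]

\emph{Step 3: patching.} Put $W=V_0+q_j$, so that $\|W\|\le2$, and let $|g|\le1$. By \eqref{eq:qq} and Step 1 for $\alpha'$, we may replace $q_j$ by $q'_{j+1}$ and commute it past $\alpha'(g)$ at a cost of $O(\kappa T)$. So $q_j\alpha'(g)V_0$ and $V_0^*\alpha'(g)q_j$ are $O(\kappa T)$. Also $q_j\alpha'(g)q_j=q_j\alpha(g)q_j+O(\eta T)$. Altogether,
\[
W^*\alpha'(g)W=f\alpha(g)f+q_j\alpha(g)q_j+O(\kappa T)=\alpha(g)+O(\kappa T).
\]
Taking $g=e$, we see that $W$ is within $O(\kappa T)$ of the unitary in its polar decomposition. Hence $\dist(\alpha,\alpha')=O(\kappa\sqrt L\,t)$. As $L$ does not depend on $\kappa$, this is at most $t/2$ for small $\kappa$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:cover}:}
Take $\eta$ from Lemma~\ref{lem:half}. The set $\V$ lies in the ball of radius $|S|^{1/2}$ about $\rho$. A set of diameter at most $t/2$ lies in the ball of radius $t/2$ about any of its points. So we may apply the lemma repeatedly, and the number of steps needed to reach radius $\sigma$ depends only on $\sigma$ and $|S|$.\qed

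\section{Free actions and approximate representations}\label{sec:free}

Let $F$ be the free group on $a_1,\dots,a_k$, and let $(e_x)_{x\in F}$ be the standard basis of $\ell^2(F)$. We write $\lambda$ for the left regular representation of any group, and omit tensor factors $1_m$. Let $C=(C_1,\dots,C_k)$ be a tuple in $M_m$ with $\|C_i\|\le r\le1/2$. Put $C_{a_i}=C_i$ and $C_{a_i^{-1}}=C_i^*$. For a letter $s=a_i^{\pm1}$, define an operator on $\ell^2(F)\otimes\C^m$ by
\begin{align*}
\pi_C(s)(e_1\otimes\zeta)&=e_1\otimes C_s\zeta+e_s\otimes(1-C_s^*C_s)^{1/2}\zeta,\\
\pi_C(s)(e_{s^{-1}}\otimes\zeta)&=e_1\otimes(1-C_sC_s^*)^{1/2}\zeta-e_s\otimes C_s^*\zeta,\\
\pi_C(s)(e_x\otimes\zeta)&=e_{sx}\otimes\zeta\qquad(x\ne1,s^{-1}).
\end{align*}
The first two lines are the unitary dilation of the contraction $C_s$, and $\pi_C(s^{-1})=\pi_C(s)^*$. So $\pi_C$ is a representation of $F$, with $\pi_0=\lambda$. This construction comes from \cite{PS} and \cite{Boz}. We include the estimate that we need.

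\begin{lemma}\label{lem:PS}
Let $h=s_1\cdots s_l$ be a reduced word and $h_j=s_1\cdots s_j$. Then $\pi_C(h)\lambda(h)^{-1}-1$ is supported on $\operatorname{span}\{e_{h_0},\dots,e_{h_l}\}\otimes\C^m$, and
\[
\|\pi_{tC}(h)-\pi_{t'C}(h)\|\le8r|t-t'|,\qquad t,t'\in[0,1].
\]
\end{lemma}
\begin{proof}
Let $\pi=\pi_{tC}$ and $\pi'=\pi_{t'C}$, and view $e_x$ as an isometry $\C^m\to\ell^2(F)\otimes\C^m$. Since $h$ is reduced, $\pi(h_{j-1})e_{s_j}=e_{h_j}$. By induction, $\pi(h_j)e_1$ has range in $\operatorname{span}\{e_{h_0},\dots,e_{h_j}\}\otimes\C^m$, and $e_1^*\pi(h_j)e_1=t^jC_{s_1}\cdots C_{s_j}$. The same applies to any subword of $h$. So the Gram matrix of the $\pi(h_j)e_1$ has $(i,j)$ entry of norm at most $r^{|i-j|}$, and its norm is at most $3$. The row
\[
\big(\pi(h_{j-1})e_1,\ \pi(h_{j-1})e_{s_j}\big)_{1\le j\le l}
\]
therefore has norm at most $2$, and likewise for $\pi'$. Now
\[
\pi(h)\pi'(h)^{-1}-1=\sum_{j=1}^l\pi(h_{j-1})\big[\pi(s_j)\pi'(s_j)^{-1}-1\big]\pi'(h_{j-1})^{-1}.
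\]
The $j$-th bracket is supported on $\operatorname{span}\{e_1,e_{s_j}\}\otimes\C^m$ and has norm at most $2r|t-t'|$. So the sum is a product of a row, a diagonal matrix and a column. This gives the estimate, and for $t=1$, $t'=0$ it gives the support.
\end{proof}

We will use the theorem of Gaboriau and Lyons \cite[Thm.~1]{GL}. It states that for a countable nonamenable group $H$, there is an essentially free measure preserving action of $\F_2$ on $[0,1]^H$ whose orbits are almost all contained in orbits of the Bernoulli shift.

\begin{proposition}\label{prop:constr}
Let $H$ be nonamenable and $k\ge2$. There is a finite set $E_0\subset H$ with the following property. Let $G\supset H$ be residually finite and generated by a finite symmetric set $E\supset E_0\cup\{e\}$, and let $0<\varepsilon\le1$. Then there exist
\begin{itemize}
\item finite sets $A\subset X$ with $|A|\ge|X|/2>0$, injections $\sigma_i:A\to X$ and maps $c_i:A\to E_0$ for $1\le i\le k$, and a constant $\Lambda$;
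\item a sequence of representations $\rho:G\to U(n)$ along which $n\to\infty$ and $\tr\rho(g)\to0$ for $g\neq e$;
\item for each $\rho$, an integer $m\ge n/\Lambda$ and isometries $v_x:\C^m\to\C^n$, $x\in X$,
\end{itemize}
such that the following holds. For each $\rho$ and each tuple $C$ in $M_m$ with $\|C_i\|\le r\le1/16$, there is a continuous path of $(E,\varepsilon)$-multiplicative maps $G\to U(n)$ from $\rho$ to a map $\varphi^C$ satisfying
\[
\|\varphi^C(g)-\rho(g)\|\le8r\quad(g\in G),\qquad v_{\sigma_i(x)}^*\varphi^C(c_i(x))v_x=C_i\quad(x\in A).
\]
\end{proposition}
\begin{proof}
Embed $F$ in $\F_2$ and restrict the Gaboriau--Lyons action to it. Write $a_i\omega=c_i(\omega)\omega$, with $c_i(\omega)\in H$. Choose $E_0$ so that, with probability greater than $3/4$, all the $c_i(\omega)$ lie in $E_0$.

Given $G$, the shift $\Omega=[0,1]^G$ is isomorphic as an $H$-space to $[0,1]^H$, and we transport the action of $F$ to it. After discarding a null set, both $G$ and $F$ act freely on $\Omega$. In this proof, lengths and distances refer to the generating set $E$.

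\emph{Step 1: an approximate cocycle over $\Omega$.} Let $T$ be an $F$-orbit. For $p\in T$, let $I_p:\ell^2(F)\to\ell^2(T)$ send $e_x$ to $\delta_{x^{-1}p}$. For $q=hp$ with $h\in F$, put
\[
u_C(q,p)=I_q\pi_C(h)I_p^{-1}\in U(\ell^2(T)\otimes\C^m).
\]
Then $u_C(q',q)u_C(q,p)=u_C(q',p)$ and $u_0=1$. By Lemma~\ref{lem:PS}, $u_C(q,p)-1$ is supported on the geodesic from $p$ to $q$ in the tree $T$.

For $T\subset G\omega$, let $|T|_\omega$ be the least length of an element $g$ with $g^{-1}\omega\in T$. Let $p_\omega(T)=g^{-1}\omega$ for the first such shortest element in a fixed enumeration of $G$. Put $\tau_\omega(T)=\max\{0,1-\varepsilon|T|_\omega\}$. This is nonzero for only finitely many $T\subset G\omega$, and $|\tau_{h\omega}(T)-\tau_\omega(T)|\le\varepsilon$ for $h\in E$.

Identify $\ell^2(G)$ with $\ell^2(G\omega)$ by $\delta_g\mapsto\delta_{g^{-1}\omega}$. The identifications at $\omega$ and at $g\omega$ differ by $\lambda(g)$. For $t\in[0,1]$, use the identification at $\omega$ to define unitaries on $\ell^2(G)\otimes\C^m$ by
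\[
W_t(g,\omega)=\bigoplus_{T\subset G\omega}u_{t\tau_\omega(T)C}\big(p_{g\omega}(T),p_\omega(T)\big),\qquad \psi_t(g,\omega)=\lambda(g)W_t(g,\omega).
\]
Then $W_0=1$, and Lemma~\ref{lem:PS} gives
\begin{gather}
\|\psi_t(g,\omega)-\psi_{t'}(g,\omega)\|\le8r|t-t'|,\label{eq:lip}\\
\|\psi_t(g,h\omega)\psi_t(h,\omega)-\psi_t(gh,\omega)\|\le8r\varepsilon\qquad(h\in E).\label{eq:coc}
\end{gather}
If $g=c_i(\omega)$ and $T=F\omega$, then $\tau_\omega(T)=1$, $p_\omega(T)=\omega$ and $p_{g\omega}(T)=a_i\omega$. Hence
\begin{equation}\label{eq:root}
\delta_e^*\,\psi_1(c_i(\omega),\omega)\,\delta_e=C_i.
\end{equation}

The operator $W_t(g,\omega)-1$ has finite support. It depends on $\omega$ only through finitely many labelled geodesics, viewed in $G$, and the corresponding numbers $|T|_\omega$. Let $\theta(\omega)$ be the list of these data for all $g\in E^2$, together with $c_1(\omega),\dots,c_k(\omega)$. This is a measurable function with countably many values, and it does not depend on $t$, $C$ or $m$.

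\emph{Step 2: passage to a finite $G$-set.} Let $\kappa>0$. Choose $\tilde\theta$, with values in the range of $\theta$, which depends on finitely many coordinates and agrees with $\theta$ outside a set of measure $\kappa$. Let $X$ be a finite quotient of $G$ into which a sufficiently large ball injects. Choose independent uniform labels $l(x)\in[0,1]$ for $x\in X$, and put
\[
\theta'(x)=\tilde\theta\big((l(g^{-1}x))_{g\in G}\big).
\]
Call $x$ \emph{good} if there is $\omega\in\Omega$ with $\theta'(gx)=\theta(g\omega)$ for all $g\in E^2$, and \emph{bad} otherwise. Each $x$ is bad with probability at most $|E^2|\kappa$. The value $\theta'(x)$ determines elements $c_i(x)$ and operators $W_t(g,x)$, $\psi_t(g,x)$ for $g\in E^2$.

Let $\chi(x)$ be the minimum of $1$ and $\varepsilon$ times the distance from $x$ to the set of bad points. Put
\[
A=\{x:\chi(x)=1\text{ and }c_i(x)\in E_0\text{ for all }i\},\qquad \sigma_i(x)=c_i(x)x.
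\]
The expected proportion of points outside $A$ is at most $1/4+\kappa+|E|^{\lceil1/\varepsilon\rceil}|E^2|\kappa$. So for small $\kappa$ we can fix labels with $|A|\ge|X|/2$.

The map $\sigma_i$ is injective on $A$. Indeed, suppose that $gx=g'x'$, where $g=c_i(x)$ and $g'=c_i(x')$. Take $\omega$ witnessing that $x$ is good, and put $\omega'=g'^{-1}g\omega$. Then $c_i(\omega)=g$ and $c_i(\omega')=g'$, so $a_i\omega=a_i\omega'$. Thus $\omega=\omega'$, $g=g'$ and $x=x'$.

Let $\rho_\infty$ be the diagonal permutation representation on $\ell^2(X)\otimes\ell^2(G)\otimes\C^m$. For $g\in E^2$ put
\[
W_t(g)=\bigoplus_{x\in X}W_{t\chi(x)}(g,x),\qquad \Psi_t(g)=\rho_\infty(g)W_t(g).
\]
Let $g,h\in E$. On the summand of a good point, \eqref{eq:lip} and \eqref{eq:coc} bound $\Psi_t(g)\Psi_t(h)-\Psi_t(gh)$ by $16r\varepsilon\le\varepsilon$. At a bad point $x$ we have $\chi(x)=0$ and $\chi(hx)\le\varepsilon$, so the same bound follows from \eqref{eq:lip} alone.

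\emph{Step 3: passage to finite dimensions.} There is a finite set $\Sigma_0\subset G$, containing $e$ and independent of $t,C,m$, such that all the $W_t(g)-1$ with $g\in E^2$ are supported on $\ell^2(X)\otimes\ell^2(\Sigma_0)\otimes\C^m$. Put $\Sigma=E\Sigma_0$ and $\Lambda=|X||\Sigma|^2$.

Let $Q$ run through finite quotients of $G$ into which $\Sigma$ and larger and larger balls inject. Let $\rho$ be the diagonal permutation representation on $\ell^2(X)\otimes\ell^2(Q)$, so that $n=|X||Q|$ and $\tr\rho(g)\to0$ for $g\neq e$. Choose a maximal family $z_1,\dots,z_m\in Q$ for which the sets $\Sigma z_j$ are disjoint. By maximality, $m\ge|Q|/|\Sigma|^2=n/\Lambda$. Define an isometry
\[
\iota:\ell^2(X)\otimes\ell^2(\Sigma)\otimes\C^m\to\C^n,\qquad \delta_x\otimes\delta_g\otimes\delta_j\mapsto\delta_x\otimes\delta_{gz_j}.
\]
On vectors supported over $\Sigma_0$, it intertwines $\rho_\infty(h)$ and $\rho(h)$ for all $h\in E$. Put
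\[
\varphi_t(g)=\rho(g)\big(1+\iota(W_t(g)-1)\iota^*\big)\quad(g\in E^2),
\]
and $\varphi_t(g)=\rho(g)$ for all other $g$. Then for $g,h\in E$,
\[
\varphi_t(gh)^*\varphi_t(g)\varphi_t(h)-1=\iota\big(\Psi_t(gh)^*\Psi_t(g)\Psi_t(h)-1\big)\iota^*.
\]
So $\varphi_t$ is $(E,\varepsilon)$-multiplicative, and $\varphi_0=\rho$. Take $\varphi^C=\varphi_1$ and $v_x\zeta=\iota(\delta_x\otimes\delta_e\otimes\zeta)$. The two assertions follow from \eqref{eq:lip} and \eqref{eq:root}.
\end{proof}

Next we show that a fixed tuple of operators is unlikely to have a compression correlated with a random tuple. Let $Y=(Y_1,\dots,Y_k)$ be independent real $m\times m$ matrices with independent centred Gaussian entries of variance $1/m$. We use two standard facts \cite{DS}. First, a $\mu$-Lipschitz function of a standard Gaussian vector exceeds its mean by $x$ with probability at most $e^{-x^2/(2\mu^2)}$. Second, $\mathbb P(\|Y_i\|>2+x)\le e^{-mx^2/2}$.

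\begin{lemma}\label{lem:gauss}
Fix $\Lambda'$. Let $U_1,\dots,U_k\in M_d$ be contractions, where $m\le d\le\Lambda'm$, and put
\[
f_U(Y)=\max_w\frac1m\operatorname{Re}\sum_{i=1}^k\Tr(w^*U_iwY_i^{T}),
\]
the maximum being over isometries $w:\C^m\to\C^d$. If $m$ is large enough in terms of $\Lambda'$, then $\mathbb P(f_U(Y)\ge10\sqrt k)\le e^{-m^2}$.
\end{lemma}
\begin{proof}
Put $\mathcal S=\sum_iU_i\otimes Y_i$. It acts on $d\times m$ matrices by $w\mapsto\sum_iU_iwY_i^T$, so $f_U(Y)\le\|\mathcal S\|$. Expand $\mathbb E\Tr(\mathcal S^*\mathcal S)^p$. The mixed moments of the $Y_i$ are nonnegative, and each word in the $U_i$ and $U_i^*$ has trace of modulus at most $d$. Since $\sum_iY_i$ has the law of $\sqrt k\,Y_1$,
\[
\mathbb E\|\mathcal S\|^{2p}\le d\,k^p\,\mathbb E\Tr(Y_1^TY_1)^p\le dm\,k^p\,\mathbb E\|Y_1\|^{2p}.
\]
Take $p=\lceil\log(dm)\rceil$. For large $m$, the tail bound gives $\mathbb E\|Y_1\|^{2p}\le3^{2p}$. Hence $\mathbb Ef_U\le3\sqrt{ek}\le5\sqrt k$. Finally, $f_U$ is $(\sqrt k/m)$-Lipschitz as a function of the standard Gaussian vector $\sqrt m\,Y$. The probability in question is thus at most $e^{-25m^2/2}$.
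\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:2}:}
By Proposition~\ref{prop:gap}, $H$ is nonamenable. Take $\eta$ from Theorem~\ref{thm:cover}, and put
\[
r=\eta/16,\qquad \delta=r/72,\qquad k=\lceil(240/r)^2\rceil.
\]
Take $E_0$ from Proposition~\ref{prop:constr}, and enlarge it to contain $S$. These choices depend only on $H$.

Let $E$ and $\varepsilon\le1$ be given. We may assume that $E$ is symmetric and contains $E_0\cup\{e\}$. We may also replace $G$ by the subgroup generated by $E$, extending our maps by $1$ outside it. Now apply Proposition~\ref{prop:constr}. Let $K$ be the constant of Theorem~\ref{thm:cover} for the radius
\[
\sigma=\delta\Lambda^{-1/2}\big/\max_{g\in E_0}|g|,
\]
where $|g|$ is again the length with respect to $S$. Note that $K$ is fixed before $\rho$ is chosen. Let $\alpha_1,\dots,\alpha_M$, with $M\le K^{b(\rho|_H)+1}$, be the centres of balls of radius $\sigma$ that cover $\V(\rho|_H,\eta)$. For each centre define
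\[
U_i^{(l)}=\sum_{x\in A}e_{\sigma_i(x),x}\otimes\alpha_l(c_i(x))\in M_{|X|}\otimes M_n,
\]
where the $e_{x',x}$ are matrix units. These are contractions because $\sigma_i$ is injective, and their size is at most $|X|\Lambda m$.

Let $\mathcal G$ be the event that $\|Y_i\|\le3$ and $\Tr(Y_iY_i^T)\ge m/2$ for all $i$. For large $m$ it has probability at least $1/2$. For $Y\in\mathcal G$ put $C=rY/3$. Suppose that there is a representation $\alpha:H\to U(n)$ with
\begin{equation}\label{eq:near}
\|\alpha(g)-\varphi^C(g)\|\le\delta\qquad(g\in E_0).
\end{equation}
Then $\alpha\in\V(\rho|_H,\eta)$, because $8r+\delta\le\eta$. So there are an index $l$ and a unitary $u$ such that $\|u^*\alpha_l(g)u-\alpha(g)\|_2\le\delta\Lambda^{-1/2}$ for $g\in E_0$. Compression to $\C^m$ increases the normalized Hilbert--Schmidt norm by a factor of at most $(n/m)^{1/2}\le\Lambda^{1/2}$. Hence for $x\in A$, the matrix $v_{\sigma_i(x)}^*u^*\alpha_l(c_i(x))uv_x$ is within $2\delta$ of $rY_i/3$ in the norm $\|\cdot\|_2$ of $M_m$. Testing against the isometry $w=|X|^{-1/2}\sum_x\delta_x\otimes uv_x$, we obtain
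\[
f_{U^{(l)}}(Y)\ge\frac{|A|}{|X|}\,k\Big(\frac r6-6\delta\Big)\ge\frac{kr}{24}\ge10\sqrt k.
\]
By Lemma~\ref{lem:gauss}, the probability that this inequality holds for some $l$ is at most
\[
K^{b(\rho|_H)+1}e^{-m^2}.
\]
By Lemma~\ref{lem:small}, $b(\rho|_H)=o(n^2)=o(m^2)$, so this bound tends to $0$. Thus for $\rho$ far enough along the sequence, there is $Y\in\mathcal G$ for which no representation satisfies \eqref{eq:near}. The path from $\rho$ to the corresponding $\varphi^C$ has the required properties.\qed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:1}:}
Suppose that $G$ is MF and matricially stable. Perturbing a separating asymptotic homomorphism, we see that finite dimensional representations separate the points of $G$. By Malcev's theorem, the finitely generated subgroups of $G$ are then residually finite. Apply Theorem~\ref{thm:2} to finite sets exhausting $G$ and to numbers $\varepsilon$ tending to $0$. The resulting maps $\varphi_1$ form an asymptotic homomorphism that stays more than $\delta$ away from all representations on the fixed finite set $E_0$. This is a contradiction.\qed

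\section{Almost flat bundles}\label{sec:af}

We recall how an approximate representation defines a vector bundle; see \cite{CGM}, \cite{CD} and \cite[\S4]{Dad}. Let $Z$ be a finite complex with a map to $BG$. Represent the associated principal bundle by a constant cocycle $(s_{ij})$ on a finite open cover. Choose nonnegative functions $\chi_i$ subordinate to the cover with $\sum_i\chi_i^2=1$. If $\varphi:G\to U(n)$ is sufficiently multiplicative on the $s_{ij}$, then
\[
P_\varphi=\sum_{i,j}e_{ij}\otimes\chi_i\chi_j\otimes\varphi(s_{ij})
\]
is close to a projection. Holomorphic functional calculus turns it into an idempotent, whose range is an almost flat bundle $\mathcal E_\varphi$ over $Z$. For a representation, this is the associated flat bundle.

The obstruction of \cite{Dad} arises when $\mathcal E_\varphi$ is not isomorphic to a flat bundle. For the groups considered here, that obstruction is never the only one.

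\begin{corollary}
Let $G$ be a finitely generated residually finite group containing an infinite finitely generated subgroup with a spectral gap in degree one. There are an asymptotic homomorphism $\varphi_j:G\to U(n_j)$ and representations $\rho_j:G\to U(n_j)$ such that:
\begin{itemize}
\item[(i)] for every finite complex $Z$ with a map to $BG$, one has $\mathcal E_{\varphi_j}\cong\mathcal E_{\rho_j}$ for all large $j$;
\item[(ii)] no subsequence of $(\varphi_j)$ can be perturbed to representations.
\end{itemize}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:2} to generating sets exhausting $G$ and to numbers $\varepsilon$ tending to $0$. Let $\rho_j$ and $\varphi_j$ be the endpoints of the $j$-th path. Then (ii) holds. For fixed $Z$ and large $j$, the path gives a continuous path of idempotents, and hence an isomorphism of the bundles at its endpoints.
\end{proof}

\end{document}
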